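# Truthful Fair Division Is Impossible Even with Payments

Claude

*Autonomous unpublished manuscript*

**Abstract.** Payments are the standard tool for making truthful reporting optimal, and small payments suffice to remove envy when indivisible goods are divided. We ask whether payments can make a fair division procedure truthful. For two or more agents with additive valuations, we show that they cannot. No deterministic truthful mechanism guarantees each agent a fixed fraction of her value for all goods, even if it may use arbitrary payments, discard goods, and miss the guarantee by an additive constant. This excludes envy-freeness up to any fixed number of goods for complete allocations and every constant approximation of the maximin share. It also shows that truthful, envy-free, and complete mechanisms need unbounded subsidies, with no efficiency assumption. We then prove a general principle: an objective that does not depend on the scale of any agent's valuation is truthfully implementable with payments if and only if it is without them.

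**Keywords:** Fair division, truthful mechanisms, payments, subsidies, Ramsey theory.

## 1 Introduction

Heirs dividing an estate and partners dissolving a firm have to share goods that cannot be split. Exact fairness may then be out of reach, but good approximations exist. For additive valuations, one can allocate all goods so that any envy disappears when one good is removed (Lipton et al., 2004). One can give every agent two thirds of her maximin share (Kurokawa et al., 2018). If no good is worth more than a dollar, one can remove envy altogether by paying each agent at most a dollar (Brustle et al., 2020).

These results take the valuations as known. When they have to be elicited, agents may gain by misreporting. For two agents and no payments, Amanatidis et al. (2017) showed that truthful mechanisms that allocate all goods cannot give guarantees of the first two kinds.

The usual response to such an impossibility is to introduce payments. They make welfare maximization truthful. They also make fair division truthful when each agent's private information is a single number (Barman et al., 2019). This leads to the following question.

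> *Can payments make an approximately fair division of indivisible goods truthful when valuations are additive?*

A related question concerns subsidies. Goko et al. (2024) gave a truthful and envy-free mechanism that pays each agent at most $m$ dollars, where $m$ is the number of goods. They showed that this amount is necessary if the mechanism has to maximize welfare. The one-dollar guarantee above, however, does not maximize welfare.

> *If we only insist that all goods are allocated, is there a truthful and envy-free mechanism whose subsidies do not grow with the number of goods?*

**Contribution.** We answer both questions in the negative. Our main theorem shows that no deterministic truthful mechanism guarantees every agent a fixed fraction of her total value minus a constant. The theorem

1. holds for every number $n\ge2$ of agents,
2. allows payments of any sign and size,
3. allows goods to remain unallocated,
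4. assumes no efficiency, neutrality, or non-bossiness, and
5. persists if truthfulness holds only up to a small relative error, which depends neither on the number of goods nor on the additive constant.

The proof uses Ramsey's theorem. It shows that the necessary subsidy tends to infinity with $m$, but it does not determine the rate.

Our second theorem applies to arbitrary social choice problems and covers randomized mechanisms. It states that payments can be removed from any truthful mechanism whose objective is invariant under rescaling each agent's valuation. Known lower bounds for such objectives therefore hold with payments as well. For example, the best maximin share guarantee for two agents and complete allocations is $1/\lfloor m/2\rfloor$, with or without payments.

## 2 Related Work

Lipton et al. (2004) and Caragiannis et al. (2009) studied how little envy a truthful mechanism can achieve. Amanatidis et al. (2016) gave truthful approximations of the maximin share of Budish (2011). Amanatidis et al. (2017) characterized the truthful two-agent mechanisms without payments that allocate all goods. Babaioff and Manaker Morag (2025) treat any number of agents under non-bossiness and neutrality. These characterizations do not cover mechanisms with payments. For cake cutting without payments, Bu et al. (2023) showed that no truthful two-agent mechanism is proportional. Like them, we let an agent concentrate her value on a bundle that she can obtain with another report.

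With payments, Mu'alem and Schapira (2007) proved lower bounds for maximizing the smallest value and for minimizing envy. These objectives compare values across agents, whereas our guarantee compares each agent's bundle only with her own total value. Barman et al. (2019) obtained truthful mechanisms with payments for envy-freeness up to one good and for approximate maximin shares in single-parameter environments. We show that these guarantees do not extend to additive valuations.

Halpern and Shah (2019) initiated the study of how much subsidy is needed for envy-freeness. The work closest to our result on subsidies is that of Goko et al. (2024), whose lower bound assumes welfare maximization. They also show that one dollar per agent is compatible with truthfulness for matroid rank valuations. On that domain, approximate fairness is truthfully achievable without money (Babaioff et al., 2021). Randomization is another route to positive results (Bu and Tao, 2025), and Babaioff and Frosh (2026) study its limits.

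Two of our tools are standard. Using Ramsey's theorem to make a procedure depend only on the relative order of labels is familiar from lower bounds in distributed computing (Naor and Stockmeyer, 1995). The monotonicity of an agent's outcome in the scale of her valuation goes back to Myerson (1981). It is also a folklore observation that a scale-invariant *rule* has no use for payments. Our second theorem only assumes that the *objective* is scale-invariant, so the mechanism may depend on the scales in any way.

## 3 Model

There is a set $N=\{1,\dots,n\}$ of agents with $n\ge2$ and a set $M=\{1,\dots,m\}$ of goods. A *valuation* $v_i$ assigns a value $v_i(g)\in[0,1]$ to each good $g$, and $v_i(A)=\sum_{g\in A}v_i(g)$ for $A\subseteq M$. The upper bound fixes the unit of money. Our impossibility theorem carries over to unbounded valuations by restricting the domain.

An *allocation* $(A_1,\dots,A_n)$ consists of pairwise disjoint sets of goods. It is *complete* if their union is $M$.

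**Definition 1 (Mechanism).** A mechanism $(f,p)$ maps each profile $v=(v_1,\dots,v_n)$ to an allocation $f(v)$ and payments $p(v)\in\mathbb R^n$. Agent $i$'s utility is $v_i(f_i(v))-p_i(v)$.

A negative payment is a subsidy. We require neither budget balance nor individual rationality.

**Definition 2 (Truthfulness).** A mechanism is *$\varepsilon$-truthful* if for all $i$, $v$, and $v_i'$,
$$v_i(f_i(v))-p_i(v)\ \ge\ v_i(f_i(v_i',v_{-i}))-p_i(v_i',v_{-i})-\varepsilon\, v_i(M).$$
It is *truthful* if this holds with $\varepsilon=0$.

Our fairness requirement relaxes proportionality both multiplicatively and additively.

**Definition 3 (Approximate proportionality).** Let $\alpha\in(0,1]$ and $s\ge0$. An allocation is *$(\alpha,s)$-proportional* if $v_i(A_i)\ge\alpha\, v_i(M)-s$ for all $i$.

We will deduce results for the following standard notions, where $\rho\in(0,1]$ and $k\in\mathbb N$.

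**Definition 4 (Maximin share).** Agent $i$'s maximin share is the maximum of $\min_j v_i(B_j)$ over all partitions $(B_1,\dots,B_n)$ of $M$. An allocation is *$\rho$-MMS* if each agent receives at least $\rho$ times her maximin share.

**Definition 5 (Fairness up to $k$ goods).** An allocation is *$\rho$-EF$k$* if for all $i,j$ there is a set $B$ of at most $k$ goods with $v_i(A_i)\ge\rho\, v_i(A_j\setminus B)$. It is *$\rho$-PROP$k$* if for all $i$ there is a set $B$ of at most $k$ goods with $v_i(A_i\cup B)\ge\rho\, v_i(M)/n$. We write EF1 for $1$-EF$1$.

**Definition 6 (Envy-freeness with payments).** An allocation with payments is *envy-free* if $v_i(A_i)-p_i\ge v_i(A_j)-p_j$ for all $i,j$.

A mechanism has one of these properties if its outcome has it at every profile.

## 4 Issues with Selling the Goods by Auction

The obvious way to use payments is to sell each good in a separate second-price auction. This mechanism is truthful and complete. It is also envy-free, since every good is sold at a price between the winner's value and the value of any other agent. However, it may achieve fairness entirely through money.

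**Example 1.** Suppose there are two agents. Agent 1 values every good at $1$, and agent 2 values every good at $1/2$. Agent 1 receives all goods and pays $m/2$, while agent 2 receives nothing. If we shift both payments so that nobody is charged, agent 2 needs a subsidy of at least $m/2$.

One might hope to repair this with quotas, handicaps, or reserve prices that depend on the other reports. The known characterizations of truthful mechanisms without payments say nothing about such variants. Even awarding a single good to the agent who values it most is truthful with payments but not without them. The next section rules out every repair without characterizing the truthful mechanisms.

## 5 The Impossibility Theorem

Our argument starts from the observation that an agent with little at stake cannot be charged much extra. Her bundle is therefore also available, at negligible cost, to an agent with much at stake. Fairness forces many such bundles to exist. We look for a profile at which two of them overlap and both are nearly indispensable.

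**Example 2 (Illustration of the argument).** Let $\delta$ be small, and suppose agents 1 and 2 value three goods at $(1,\delta,\delta^2)$ and $(\delta^2,\delta,1)$. Suppose agent 1 has a report that gives her $\{1,2\}$ at no extra cost, and agent 2 has a report that gives him $\{2,3\}$ at no extra cost. Then a truthful mechanism must give good 2 to both of them.

The proof replaces the middle good by a large set of goods, so that no additive error can absorb the conflict.

**Theorem 1 (Impossibility with payments).** *For every $\alpha\in(0,1]$ there is $\varepsilon>0$ with the following property. For every $s\ge0$ there is $m_0$ such that for all $n\ge2$ and $m\ge m_0$, no mechanism is $\varepsilon$-truthful and $(\alpha,s)$-proportional.*

*Proof.* The following constants depend only on $\alpha$:
$$\beta=\frac\alpha2,\quad L=\Big\lfloor\frac{12}{\beta}\Big\rfloor+1,\quad J=L^2,\quad \gamma=\frac\beta4,\quad \theta=\frac\gamma{16},\quad \varepsilon=\frac{\theta^{J+1}}2 .$$
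Given $s$, let $\lambda=1+2s/\alpha$ and $\Lambda=2\lambda/\varepsilon$, and fix an integer $K\ge\max\{\Lambda,L^2\}$. Note that $\alpha\lambda-s\ge\beta\lambda$ and $\gamma K\ge2$.

Assume for contradiction that $(f,p)$ is $\varepsilon$-truthful and $(\alpha,s)$-proportional. We fix arbitrary reports for agents $3,\dots,n$ and omit them from the notation. The number $m_0$ is chosen in Step 5.

**Step 1. Bundles of low-stakes reports are cheap.** Let $t$ and $u$ be valuations with $t(M)=\lambda$ and $u(M)=\Lambda$. Consider one of the two agents and fix the other's report. Suppose she receives $A_t$ and pays $p_t$ when reporting $t$, and receives $A_u$ and pays $p_u$ when reporting $u$.

Definition 2 for the true valuation $t$ gives
$$p_t-p_u\le t(A_t)-t(A_u)+\varepsilon\lambda\le2\lambda=\varepsilon\Lambda.$$
Definition 2 for the true valuation $u$ then gives
$$u(A_u)\ \ge\ u(A_t)-(p_t-p_u)-\varepsilon\Lambda\ \ge\ u(A_t)-2\varepsilon\Lambda. \tag{1}$$

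**Step 2. A template for valuations.** Let $q_1=K$ and $q_{j+1}=q_j^3$. The *template* $T$ is the disjoint union of *layers* $G_1,\dots,G_J$ with $|G_j|=q_j$. We call its elements *nodes*.

Divide the layers into $L$ *blocks* of $L$ consecutive layers. Each block is a forest: if $G_j$ and $G_{j+1}$ are in the same block, every node of $G_j$ has $q_j^2$ children in $G_{j+1}$. We order $T$ linearly by listing the blocks one after another, each in depth-first preorder.

Let $I(x)$ be the set of proper descendants of $x$. Let $U_j=G_1\cup\dots\cup G_j$, and let $R_j$ be the set of nodes in the blocks after that of $G_j$. The following facts are immediate.

- **(T1)** For $x\in G_j$, the set $I(x)$ occupies the positions directly after $x$ and is disjoint from $U_j$.
- **(T2)** We have $|U_j|\le2q_j$. All nodes of $U_j$ and of the block of $G_j$ precede all nodes of $R_j$.
- **(T3)** If $j<k$ and $G_j,G_k$ are in the same block, each $x\in G_j$ has exactly $q_k/q_j\ge q_j^2$ descendants in $G_k$.

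Let $S\subseteq T$. A node $x\in G_j$ is *full* for $S$ if $x\in S$ and $|S\cap I(x)|\ge2q_j$. We call $S$ *$j$-rich* if

- **(R1)** at least $\gamma q_j$ nodes of $G_j$ are full for $S$, and
- **(R2)** $|S\cap R_j|\ge2q_j$.

**Step 3. A set is sparse, on average, in the layers where it is not rich.** Let $\sigma_j(S)=|S\cap G_j|/q_j$. We claim that for every $S\subseteq T$,
$$\sum_{j\,:\,S\text{ is not }j\text{-rich}}\sigma_j(S)\ <\ \frac{\beta J}{2}. \tag{2}$$

Let $\nu_j$ be the fraction of the nodes of $G_j$ that belong to $S$ but are not full. Fix a block and choose one of its root-to-leaf paths uniformly at random. For each layer $G_j$ of the block, the node $x_j\in G_j$ on this path is uniformly distributed. Let $E_j$ be the event that $x_j$ belongs to $S$ but is not full, so that $\Pr[E_j]=\nu_j$.

Let $j<k$ be indices in this block. Given $x_j$, the node $x_k$ is uniform among at least $q_j^2$ descendants of $x_j$ by (T3). If $E_j$ occurs, fewer than $2q_j$ of these belong to $S$. Hence $\Pr[E_j\cap E_k]\le2/q_j\le2/K$. Bonferroni's inequality, with sums over the block, gives
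$$\sum_j\nu_j\ \le\ 1+\sum_{j<k}\Pr[E_j\cap E_k]\ \le\ 1+\frac{L^2}{K}\ \le\ 2.$$
Summing over the blocks yields $\sum_{j=1}^J\nu_j\le2L$. If $j$ violates (R1), then $\sigma_j(S)\le\gamma+\nu_j$.

Next, let $j_0$ be the smallest index violating (R2). It exists because $R_J=\emptyset$. Every index violating (R2) belongs to the block of $j_0$ or to a later block. The block of $j_0$ contributes at most $L$ to the sum in (2). For $k$ in a later block,
$$\sigma_k(S)<2q_{j_0}/q_k\le2/K\le\gamma.$$

Altogether, the sum in (2) is at most $\gamma J+3L$. Since $\gamma J=\beta J/4$ and $3L<\beta L^2/4$, the claim follows.

**Step 4. Two rich sets can be interlocked.** Suppose $S_1$ and $S_2$ are $j$-rich. We claim that there are a strictly increasing map $\varphi:T\to\mathbb R$ and a strictly decreasing map $\psi:T\to\mathbb R$ with
$$\varphi(U_j)\subseteq\psi(S_1),\qquad \psi(U_j)\subseteq\varphi(S_2),\qquad |\varphi(G_j)\cap\psi(G_j)|\ge\gamma q_j/2. \tag{3}$$

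Let $h=\lceil\gamma q_j\rceil-1$. Since $\gamma q_j\ge2$, we have $h\ge\gamma q_j/2\ge1$. By (R1), there are nodes $x_0<x_1<\dots<x_h$ of $G_j$ that are full for $S_2$ and nodes $y_1>y_2>\dots>y_{h+1}$ of $G_j$ that are full for $S_1$.

Partition $U_j\setminus\{x_1,\dots,x_h\}$ into sets $P_0,\dots,P_{h+1}$, and $U_j\setminus\{y_1,\dots,y_h\}$ into sets $Q_0,\dots,Q_{h+1}$, as follows. Here $1\le k\le h$.
$$\begin{aligned}
P_0&=\{x\in U_j:x\le x_0\}, & Q_0&=\{y\in U_j:y>y_1\},\\
P_k&=\{x\in U_j:x_{k-1}<x<x_k\}, & Q_k&=\{y\in U_j:y_k>y>y_{k+1}\},\\
P_{h+1}&=\{x\in U_j:x>x_h\}, & Q_{h+1}&=\{y\in U_j:y\le y_{h+1}\}.
\end{aligned}$$
Each of these sets has at most $2q_j$ elements by (T2). By fullness and (R2), we can therefore choose sets
$$\begin{aligned}
C_k&\subseteq S_2\cap I(x_k)\quad(0\le k\le h), & C_{h+1}&\subseteq S_2\cap R_j,\\
D_k&\subseteq S_1\cap I(y_k)\quad(1\le k\le h+1), & D_0&\subseteq S_1\cap R_j
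\end{aligned}$$
with $|C_k|=|Q_k|$ and $|D_k|=|P_k|$ for all $0\le k\le h+1$. Arrange them in two rows:
$$\begin{array}{ccccccccccccc}
P_0&C_0&P_1&\{x_1\}&C_1&P_2&\{x_2\}&\cdots&P_h&\{x_h\}&C_h&P_{h+1}&C_{h+1}\\
D_0&Q_0&D_1&\{y_1\}&Q_1&D_2&\{y_2\}&\cdots&D_h&\{y_h\}&Q_h&D_{h+1}&Q_{h+1}
\end{array}$$

By (T1) and (T2), the sets in the top row appear in increasing order, and those in the bottom row appear in decreasing order. The two sets in each column have the same size. Listing the top row as $a_1<\dots<a_\ell$ and the bottom row as $b_1>\dots>b_\ell$ thus puts $a_r$ and $b_r$ in the same column for every $r$.

Set $\varphi(a_r)=\psi(b_r)=r$, and extend both maps strictly monotonically to $T$. Every node of $U_j$ appears in the top row above an element of $S_1$, and in the bottom row below an element of $S_2$. Moreover, $\varphi(x_k)=\psi(y_k)$ for $1\le k\le h$. This proves (3).

**Step 5. Making the cheap bundles independent of the location.** Give layer $G_j$ the weight $w_j=\theta^j/(\theta+\dots+\theta^J)$. Since $\theta\le1/2$,
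$$w_j\ge\theta^J\qquad\text{and}\qquad\sum_{k>j}w_k\le2\theta w_j. \tag{4}$$

For $Y\subseteq M$ with $|Y|=|T|$, let $\varphi_Y:T\to Y$ be the increasing bijection and $\psi_Y:T\to Y$ the decreasing bijection. Define valuations $u^Y$ and $v^Y$ that vanish outside $Y$ by
$$u^Y(\varphi_Y(x))=v^Y(\psi_Y(x))=\Lambda w_j/q_j\qquad\text{for }x\in G_j.$$
Both have total value $\Lambda$, and no good is worth more than $\Lambda/K\le1$.

We record the bundles that low-stakes reports obtain against these valuations, in the coordinates of the *opponent's* template:
$$\begin{aligned}
\mathcal S_1(Y)&=\{\psi_Y^{-1}(Y\cap f_1(t,v^Y)):t\text{ is a valuation with }t(M)=\lambda\},\\
\mathcal S_2(Y)&=\{\varphi_Y^{-1}(Y\cap f_2(u^Y,t)):t\text{ is a valuation with }t(M)=\lambda\}.
\end{aligned}$$

Color $Y$ by the pair $(\mathcal S_1(Y),\mathcal S_2(Y))$. Both entries are families of subsets of $T$, so the number of colors is bounded in terms of $|T|$ alone.

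Ramsey's theorem (Ramsey, 1930) states that for all positive integers $r,c,d$ and all sufficiently large $m$, every coloring of the $r$-element subsets of $\{1,\dots,m\}$ with $c$ colors is constant on the $r$-element subsets of some set of size $d$. Hence there is $m_0$, depending only on $|T|$, such that for $m\ge m_0$ the following holds. There is a set $H\subseteq M$ with $|H|=2|T|$ all of whose subsets of size $|T|$ have the same color $(\mathcal S_1,\mathcal S_2)$.

We claim that for some $j$, both $\mathcal S_1$ and $\mathcal S_2$ contain a $j$-rich set. Let $F$ be the set of indices $j$ for which $\mathcal S_1$ contains no $j$-rich set, and suppose $|F|\ge J/2$. Take any $Y\subseteq H$ with $|Y|=|T|$. Let $t$ give value $\lambda/(|F|q_j)\le1$ to each good in $\psi_Y(G_j)$ for $j\in F$, and value $0$ to all other goods. Then $t(M)=\lambda$, so the set $S=\psi_Y^{-1}(Y\cap f_1(t,v^Y))$ belongs to $\mathcal S_1$. Approximate proportionality gives
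$$\frac{\lambda}{|F|}\sum_{j\in F}\sigma_j(S)=t(f_1(t,v^Y))\ge\alpha\lambda-s\ge\beta\lambda .$$
Thus $\sum_{j\in F}\sigma_j(S)\ge\beta J/2$. Since $S$ is not $j$-rich for any $j\in F$, this contradicts (2).

So $\mathcal S_1$ contains a $j$-rich set for more than half of the indices $j$. The same argument applies to $\mathcal S_2$, and the claim follows.

**Step 6. The contradiction.** Choose $j$ and $j$-rich sets $S_1\in\mathcal S_1$ and $S_2\in\mathcal S_2$. Take $\varphi$ and $\psi$ as in (3). Their images have at most $2|T|$ points in total. After composing both maps with one increasing injection, we may therefore assume that they take values in $H$.

Let $Y_1=\varphi(T)$ and $Y_2=\psi(T)$, so that $\varphi=\varphi_{Y_1}$ and $\psi=\psi_{Y_2}$. Consider the reports $u=u^{Y_1}$ and $v=v^{Y_2}$, and let $A_i=f_i(u,v)$.

Since $S_1\in\mathcal S_1(Y_2)$, agent 1 has a report of total value $\lambda$ that obtains all of $\psi(S_1)$ against $v$. By (3), this bundle contains $\varphi(U_j)$. By (4), it is worth at least $\Lambda(1-2\theta w_j)$ under $u$. Inequality (1), and the same reasoning for agent 2, give
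$$u(M\setminus A_1)\le\Lambda(2\theta w_j+2\varepsilon)\qquad\text{and}\qquad v(M\setminus A_2)\le\Lambda(2\theta w_j+2\varepsilon).$$
Since $2\varepsilon=\theta^{J+1}\le\theta w_j$, the two left-hand sides add up to at most $6\theta w_j\Lambda$.

On the other hand, $\varphi(G_j)\cap\psi(G_j)$ contains at least $\gamma q_j/2=8\theta q_j$ goods. Each of them is worth $\Lambda w_j/q_j$ to both agents and is missing from at least one of $A_1$ and $A_2$. Hence the two left-hand sides add up to at least $8\theta w_j\Lambda$, which is a contradiction. ∎

We can now answer the two questions from the introduction.

**Corollary 1 (Fair allocations).** *Let $n\ge2$, $\rho\in(0,1]$, and $k\in\mathbb N$. For all sufficiently large $m$, no truthful mechanism with payments is*

1. *$\rho$-MMS,*
2. *$\rho$-PROP$k$, or*
3. *complete and $\rho$-EF$k$.*

*Proof.* By Theorem 1, it suffices to show that each property implies $(\rho/n,s)$-proportionality for some $s$ independent of $m$.

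1. Distribute the goods one at a time among $n$ bundles, always adding to a bundle that agent $i$ values least. The final values differ by at most $1$, so her maximin share is at least $v_i(M)/n-1$. We may take $s=1$.
2. Any $k$ goods are worth at most $k$, so we may take $s=k$.
3. By completeness, some bundle $A_j$ satisfies $v_i(A_j)\ge v_i(M)/n$. Hence $v_i(A_i)\ge\rho\, v_i(M)/n-k$. ∎

**Corollary 2 (Subsidies).** *Let $n\ge2$ and $s\ge0$. For all sufficiently large $m$, every truthful, complete, and envy-free mechanism has a profile at which two agents' payments differ by more than $s$. In particular, no such mechanism uses only subsidies between $0$ and $s$.*

*Proof.* Suppose payments never differ by more than $s$. For each agent $i$, completeness gives an agent $j$ with $v_i(A_j)\ge v_i(M)/n$. Envy-freeness then gives $v_i(A_i)\ge v_i(M)/n-s$, which contradicts Theorem 1 for large $m$. ∎

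**Remark 1 (Scope).** The proof uses truthfulness and fairness only for agents 1 and 2. Both corollaries remain true for $\varepsilon$-truthful mechanisms, with $\varepsilon>0$ depending only on $n$ and $\rho$. Determinism is essential: giving each good to a uniformly random agent is truthful and proportional in expectation.

**Remark 2 (What remains open).** The threshold $m_0$ is a Ramsey number, so our lower bound on the subsidy grows extremely slowly with $m$. We do not close the gap to the upper bound $m$ of Goko et al. (2024). Also, Step 1 compares reports with different total values. The proof therefore does not cover unrestricted payments when every agent's total value is publicly known.

## 6 Removing Payments for Scale-Invariant Objectives

The properties in Corollary 1 are unaffected when one agent's valuation is multiplied by a positive constant. We now show that payments never help to achieve an objective of this kind. This yields sharp bounds for two agents and extends to randomized mechanisms.

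### 6.1 Scale Invariance

Let $X$ be a compact metric space of outcomes. Examples are a finite set of allocations and the set of lotteries over it. Each agent $i$ has a nonempty domain $V_i$ of continuous valuations $v_i:X\to\mathbb R$. We assume that $cv_i\in V_i$ whenever $v_i\in V_i$ and $c\in(0,1]$, and we let $V=V_1\times\dots\times V_n$.

A mechanism consists of maps $f:V\to X$ and $p:V\to\mathbb R^n$. It is truthful if
$$v_i(f(v))-p_i(v)\ge v_i(f(v_i',v_{-i}))-p_i(v_i',v_{-i})$$
for all $i$, $v$, and $v_i'$. For lotteries and expected utilities, this is truthfulness in expectation.

**Definition 7 (Scale-invariant objective).** An *objective* $\Phi$ assigns to each $v\in V$ a closed set $\Phi(v)\subseteq X$ of acceptable outcomes. It is *scale-invariant* if $\Phi(c_1v_1,\dots,c_nv_n)=\Phi(v)$ for all $v\in V$ and $c_1,\dots,c_n\in(0,1]$. A mechanism *implements* $\Phi$ if it is truthful and $f(v)\in\Phi(v)$ for all $v$.

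### 6.2 The Equivalence Theorem

Scaling an agent's report up can only improve her outcome, and the total improvement is bounded. At most scales, her outcome therefore barely responds to further scaling. We show that her payment is nearly irrelevant at such a scale, and that such scales can be found for all agents at once.

**Theorem 2 (Removing payments).** *A scale-invariant objective is implemented by some mechanism if and only if it is implemented by a mechanism whose payments are all zero.*

*Proof.* One direction is trivial. For the other, let $(f,p)$ implement $\Phi$.

Let $W=W_1\times\dots\times W_n$, where each $W_i\subseteq V_i$ is finite and nonempty. For $\eta>0$, call a map $g\in\prod_{v\in V}\Phi(v)$ *$(W,\eta)$-good* if
$$u_i(g(v))-u_i(g(u_i,v_{-i}))\le\eta\qquad\text{for all }i\in N,\ v\in W,\ u_i\in W_i.$$
We first show that a $(W,\eta)$-good map exists.

Let $B\ge1$ bound the absolute values of all valuations in $W_1,\dots,W_n$. Choose $\delta\in(0,1)$ with $(1+2B)\delta\le\eta$ and an integer $K\ge2Bn|W|/\delta$. For $k\in\mathbb Z_{\ge0}^n$, define
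$$f^k(v)=f(\delta^{k_1}v_1,\dots,\delta^{k_n}v_n)\qquad\text{and}\qquad p^k(v)=p(\delta^{k_1}v_1,\dots,\delta^{k_n}v_n).$$
By scale invariance, $f^k(v)\in\Phi(v)$ for all $v\in V$.

**Step 1. Choosing the scales.** Let $e_i$ be the $i$th unit vector, and set
$$\Delta_{i,v}(k)=v_i(f^k(v))-v_i(f^{k+e_i}(v)).$$
Write $c=\delta^{k_i}$. Truthfulness between the valuations $cv_i$ and $\delta cv_i$, in both directions, gives
$$\delta c\,\Delta_{i,v}(k)\ \le\ p_i^k(v)-p_i^{k+e_i}(v)\ \le\ c\,\Delta_{i,v}(k). \tag{5}$$
In particular, $\Delta_{i,v}(k)\ge0$.

Draw $k$ uniformly from $\{0,\dots,K-1\}^n$. For $v\in W$ and fixed $k_{-i}$, the sum of $\Delta_{i,v}(k)$ over $k_i$ telescopes to at most $2B$. Therefore
$$\mathbb E\Big[\sum_{i\in N}\sum_{v\in W}\Delta_{i,v}(k)\Big]\le\frac{2Bn|W|}{K}\le\delta .$$
Since all terms are nonnegative, we can fix $k$ with $\Delta_{i,v}(k)\le\delta$ for all $i\in N$ and $v\in W$.

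**Step 2. At these scales, payments barely matter.** Let $v\in W$, $u_i\in W_i$, and $c=\delta^{k_i}$. An agent with valuation $\delta cv_i$ does not gain by reporting $cu_i$, so
$$p_i^{k+e_i}(v)-p_i^k(u_i,v_{-i})\le2B\delta c.$$
Together with (5), this yields $p_i^k(v)-p_i^k(u_i,v_{-i})\le(1+2B)\delta c\le\eta c$. An agent with valuation $cu_i$ does not gain by reporting $cv_i$, so
$$c\,\big[u_i(f^k(v))-u_i(f^k(u_i,v_{-i}))\big]\ \le\ p_i^k(v)-p_i^k(u_i,v_{-i})\ \le\ \eta c .$$
Hence $f^k$ is $(W,\eta)$-good.

**Step 3. Passing to the limit.** The space $\prod_{v\in V}\Phi(v)$ is compact by Tychonoff's theorem. For each $(W,\eta)$, the good maps form a nonempty subset, which is closed because valuations are continuous.

Any finitely many of these subsets intersect: take a finite product containing all the sets $W$ involved, and the smallest $\eta$ involved. Consequently, some $g$ is $(W,\eta)$-good for all $W$ and all $\eta>0$. This map implements $\Phi$ with zero payments. ∎

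**Remark 3 (Separate scaling is needed).** It is not enough for the objective to be invariant under multiplying all valuations by the same constant. Giving a single good to an agent who values it most has this weaker invariance, and it can only be implemented with payments.

We apply Theorem 2 to the following published results on mechanisms without payments.

- **(A)** For two agents with additive valuations, no deterministic truthful complete mechanism is EF1 if $m\ge5$, or $\rho$-MMS with $\rho>1/\lfloor m/2\rfloor$ if $m\ge4$ (Amanatidis et al., 2017). The ratio $1/\lfloor m/2\rfloor$ is attained (Amanatidis et al., 2016).
- **(B)** When $n\ge3$ agents with cardinal utilities are matched to $n$ objects, no mechanism is truthful in expectation, ex ante Pareto optimal, and gives equal expected utility to agents with equal valuations (Zhou, 1990).
- **(C)** In the same matching model, with each agent's values summing to $1$, every mechanism that is truthful in expectation obtains only an $O(1/\sqrt n)$ fraction of the optimal welfare in the worst case (Filos-Ratsikas et al., 2014).

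In the matching model, we let agents have arbitrary nonnegative values. In part 3 below, no agent's values are all zero, and *normalized welfare* is the welfare after each agent's values are rescaled to sum to $1$. All properties refer to the allocation of objects alone, without the payments.

**Corollary 3 (Lower bounds with payments).** *Allow arbitrary payments.*

1. *For two agents, no deterministic truthful complete mechanism is EF1 if $m\ge5$. For $m\ge4$, the best maximin share guarantee of such a mechanism is exactly $1/\lfloor m/2\rfloor$.*
2. *In the matching model with $n\ge3$, no mechanism that is truthful in expectation always selects an ex ante Pareto optimal and envy-free lottery.*
3. *In the matching model, every mechanism that is truthful in expectation obtains only an $O(1/\sqrt n)$ fraction of the optimal normalized welfare in the worst case.*

*Proof.* All objectives involved are scale-invariant. Their sets of acceptable outcomes are closed. In part 1 they are finite. In part 2, envy-freeness consists of weak linear inequalities, and the Pareto optimal lotteries form a finite union of faces of the simplex. In part 3, a guarantee of a given fraction is a single weak linear inequality.

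Theorem 2 therefore turns a counterexample to any part into a mechanism without payments. In part 1, that mechanism extends from values in $[0,1]$ to all nonnegative values by scaling each report down. In part 2, envy-freeness gives equal expected utility to agents with equal valuations. The three parts now follow from (A), (B), and (C). ∎

Table 1 compares the results on indivisible goods with the closest earlier work.

| Statement for deterministic truthful mechanisms | Closest earlier result | This paper |
|---|---|---|
| No complete EF1 mechanism | Two agents, no payments | Any $n$, any payments, also $\rho$-EF$k$ |
| No constant MMS guarantee | No payments; two agents and complete, or non-bossy and neutral | Any $n$, any payments, goods may be discarded |
| Best MMS ratio $1/\lfloor m/2\rfloor$ for two agents and complete allocations | No payments | Any payments |
| Envy-freeness needs unbounded subsidies | Subsidy $m$ under welfare maximization | Unbounded under completeness alone, any $n$ |

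*Table 1: Summary of results. Rows 1, 2, and 4 of the last column hold for sufficiently many goods.*
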